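\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}

\title{\bf On the Boltzmann equation in simple shear:\\ asymptotic states for soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nonlinear Boltzmann equation in a simple shear flow, with a cutoff kernel of homogeneity $\gamma\in(-2,0)$. This is the hyperbolic-dominated regime of James, Nota and Vel\'azquez. The shear rate and the size of the data are arbitrary.
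When $-1<\gamma<0$, we determine the large-time velocity distribution on the logarithmic scale. It is asymptotically periodic in $\log\log t$, it is never self-similar, and it is described by an atomless probability measure on a circle. This measure depends on the initial datum, and the measures that occur are dense among all probability measures.
When $\gamma<-1$, collisions were predicted to freeze. We prove that they do not: almost every particle collides infinitely often, and no solution is asymptotic in $L^1$ to a collisionless one.
The proofs rest on the operator obtained by inverting the transport part along characteristics and composing with the jump part.

\medskip\noindent\textbf{Key words.} Boltzmann equation, homoenergetic solution, soft potentials, advective nonlocal operator, frozen collisions.

\smallskip\noindent\textbf{2020 Mathematics Subject Classification.} Primary: 35Q20, 35B40. Secondary: 82C40, 60J76.
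\end{abstract}

\section{Introduction}

This article is concerned with the behaviour, as $t\to+\infty$, of the probability densities $f_t(v)$ on $\R^3$ that solve
\begin{equation}\label{eq:main}
\partial_tf-Kv_2\,\partial_{v_1}f=Q(f,f):=\int_{\R^3}\int_{\mathbb S^2}B\,(f'f'_*-ff_*)\dd\sigma\dd v_*,
\qquad B=|q|^{\gamma}\,b\Big(\frac{q}{|q|}\cdot\sigma\Big).
\end{equation}
Here $K>0$ is the shear rate, $q=v-v_*$, and $f_*,f',f'_*$ are the values of $f_t$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|q|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|q|}2\sigma .
\]
We treat \emph{soft potentials}, $\gamma<0$, with no smallness assumption.
\medskip

If $f$ solves \eqref{eq:main}, then $f_t(v_1-Kx_2,v_2,v_3)$ solves the spatially inhomogeneous Boltzmann equation. Such \emph{homoenergetic} solutions go back to Truesdell \cite{Tr} and Galkin \cite{Ga}, and they are a standard model of a gas kept far from equilibrium \cite{GS}. James, Nota and Vel\'azquez \cite{JNV1,JNV2,JNV3} divided their large-time behaviour into three regimes. For simple shear these correspond to the sign of $\gamma$; see the survey \cite{NV1}.
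\medskip

\noindent\textbf{Maxwell molecules and hard potentials.} When $\gamma=0$, shear and collisions balance. For small $K$ there are self-similar solutions \cite{JNV1}, and they are stable \cite{BNV,DL1,Ke1}. When $\gamma>0$, collisions dominate and one expects a Maxwellian of growing temperature \cite{JNV2}. This was proved in perturbative settings by Kepka \cite{Ke2} and by Duan and Liu \cite{DL2}.
\medskip

\noindent\textbf{Soft potentials.} When $\gamma<0$, collisions become rarer as the gas heats up, and there is no equilibrium to perturb. The formal analysis of \cite{JNV3,NV1} separates two cases. For $\gamma<-1$ it predicts \emph{frozen collisions}: relative velocities grow like $t$, the rate $t^\gamma$ is integrable, and the gas is eventually transported by the shear alone. For $-1\le\gamma<0$, collisions are rare but not negligible, and the description of the solutions was left open.

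The closest earlier works are the following two. Miele, Nota and Vel\'azquez \cite{MNV} derived formal asymptotics for the \emph{linear} Rayleigh--Boltzmann equation with $-1<\gamma<0$, and interpreted them in terms of long flights separated by jumps. The recent preprint of Nota and Vel\'azquez \cite{NV2} deals with non-Maxwellian asymptotics for Boltzmann flows under strong shear. We were not able to consult its full text, and we claim no priority for any asymptotic law that it contains. We know of no earlier theorem that describes the general solution of \eqref{eq:main} at large times for some $\gamma<0$.

We give such a description, on the logarithmic scale, for all $-1<\gamma<0$. We also disprove the frozen-collision prediction. For $\gamma\le-1$ we do not identify the behaviour that replaces it.
\medskip

\noindent\textbf{Advective nonlocal operators.} Our approach resembles that of Ducrot, Griette and Liang \cite{DGL}. They study $\mathcal A+\mathcal B$, where $\mathcal A$ is a transport operator on the circle and $\mathcal B$ is a positive integral operator. They invert $\lambda-\mathcal A$ along characteristics and observe that, since $\mathcal B$ regularizes, the product $(\lambda-\mathcal A)^{-1}\mathcal B$ can still be defined and estimated where the resolvent is unbounded. Two-sided bounds reduce this product to a scalar integral. They obtain a continuum of principal eigenvalues, and a continuum of asymptotic states for a nonlinear equation.

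We use the same kind of splitting for \eqref{eq:main}, with $\mathcal A$ made of the shear and the loss term, $\mathcal B$ the gain term, and $\lambda=0$. The resolvent is unbounded because the collision frequency has no positive lower bound. The product $\mathcal T$ leads from one collision to the next. The angular average in $\mathcal B$ reduces it to a scalar integral, with constants that \emph{do not depend on the unknown solution}. This uniformity is what makes the nonlinear problem tractable. The Krein--Rutman theorem, which \cite{DGL} applies to the product, is not available here, so we iterate $\mathcal T$ directly.
\medskip

\noindent\textbf{Other tools.} The representation of a solution by a tagged particle is due to Tanaka \cite{Ta}. To control collisions of small relative speed, we combine an interaction functional in the spirit of Bony \cite{Bo} with Villani's bound of the collision operator by the entropy production \cite{Vi}. The doubly exponential growth that we find resembles that of branching processes with infinite mean \cite{Da}.
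\medskip

Section \ref{sec:results} contains the statements. Section \ref{sec:process} gives the basic properties of the tagged particle. In Section \ref{sec:construction} we estimate $\mathcal T$ and construct the asymptotic state for $-1<\gamma<0$. Section \ref{sec:appl} proves the multiplicity of asymptotic states and the absence of scattering. The Cauchy problem is treated in Appendix \ref{app}.

\section{Main results}\label{sec:results}

\begin{assumption}\label{ass}
We have $K>0$ and $\gamma=-a$ with $0<a<2$. The function $b\geq0$ is bounded, and $\int_{\mathbb S^2}b(e\cdot\sigma)\dd\sigma=1$ for $|e|=1$.
\end{assumption}

This assumption holds throughout. We write $v_\perp=(v_2,v_3)$, and we denote the shear flow, the collision frequency, the entropy and the entropy production by
\begin{gather*}
S_tv=(v_1-Ktv_2,v_2,v_3),\qquad \nu(t,v)=\int|v-v_*|^{-a}f_t(v_*)\dd v_*,\\
H(f)=\int f\log f,\qquad D(f)=\frac14\iiint B\,(ff_*-f'f_*')\log\frac{ff_*}{f'f'_*}.
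\end{gather*}

\begin{definition}[Solution]\label{def:sol}
A \emph{solution} is a family of probability densities $f\in C([0,\infty);L^1)$ such that $\sup_v\nu(t,v)$ and $\int|v|^2f_t$ are locally bounded in $t$, and
\[
f_t\circ S_t=f_0+\int_0^tQ(f_s,f_s)\circ S_s\dd s,\qquad H(f_t)+\int_0^tD(f_s)\dd s\le H(f_0)<\infty .
\]
\end{definition}

Every probability density with finite energy and finite Fisher information generates exactly one solution (Proposition \ref{prop:cauchy}).

Given a solution, the \emph{tagged particle} is the following Markov process $V(t)$. The initial velocity has law $f_0$. Between jumps, $V$ follows the flow $S_t$. It jumps from $v$ to $v'$ with intensity $Bf_t(v_*)\dd v_*\dd\sigma\dd t$. We call $t_1<t_2<\cdots$ the collision times and $u_n=|v-v_*|$ the relative speed in the $n$th collision. The law of $V(t)$ is $f_t$; see Section \ref{sec:process}.

\subsection{The collisions never freeze}

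\begin{theorem}[No frozen collisions]\label{thm:frozen}
Let $f$ be a solution.
\begin{enumerate}
\item Almost surely, the tagged particle collides infinitely many times.
\item Let $R(t)\geq1$ be nondecreasing, with $R(t)=o\big((\log t)^{1/a}\big)$. Let $\varrho_t$ be the density of the image of $f_t\one_{|v_\perp|\le R(t)}$ under $v\mapsto v_1/(tR(t))$. Then
\[
\lim_{T\to\infty}\frac1{\log T}\int_1^T\Big(\int_{-1}^1\min(\varrho_t(x),1)\dd x\Big)\frac{\dd t}t=0 .
\]
\item The family $f_t\circ S_t$ has no limit in $L^1$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

\noindent Assertion 1 is proved in subsection \ref{sec:infinite}, by an argument valid for every $a>0$. The other two are proved in subsection \ref{sec:scattering}.

The formal prediction fails for the following reason. A freely sheared gas fills a tube of length $t$ and bounded section. A fraction $1/t$ of all pairs therefore has bounded relative velocity, and $1/t$ is not integrable.

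\subsection{The homogeneity lies between $-1$ and $0$}

In this subsection $0<a<1$, and we set
\[
\theta=\frac1{1-a}>1,\qquad\text{so that}\quad 1+a\theta=\theta .
\]
The following heuristic explains this number. After a collision of relative speed $u\gg1$, the speed grows like $u\tau$ with the flight time $\tau$. The next collision occurs when $\tau(u\tau)^{-a}\approx1$. This gives $\tau\approx u^{a\theta}$ and a new relative speed $u^\theta$.

\begin{theorem}[The sequence of collisions]\label{thm:path}
Let $f$ be a solution. There is a random variable $Z\in(0,\infty)$, whose law has no atom, such that almost surely
\begin{equation}\label{eq:path}
\log u_n=Z\theta^n+O(n),\qquad \log t_n=aZ\theta^n+O(n).
\end{equation}
In particular, the number of collisions before time $t$ is $\log\log t/\log\theta+O(1)$.
\end{theorem}

\begin{definition}[Asymptotic state]
The \emph{asymptotic state} of $f$ is the law $\mu$ of $\log(aZ)/\log\theta$ on the circle $\R/\mathbb Z$.
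\end{definition}

With $\{x\}$ denoting the fractional part of $x$, define
\[
s(t)=\frac{\log\log t}{\log\theta},\qquad p(x)=\frac{(1-a)^{\{x\}}}{a}\in\Big(\frac1a-1,\frac1a\Big].
\]

\begin{theorem}[Large-time behaviour]\label{thm:law}
Let $f$ be a solution with asymptotic state $\mu$. For every bounded continuous $F:\R^3\to\R$, as $t\to\infty$,
\begin{equation}\label{eq:law}
\int F\Big(\frac{v_1}{Ktv_2},\frac{\log|v_2|}{\log t},\frac{\log|v_3|}{\log t}\Big)f_t(v)\dd v
-\int_{\R/\mathbb Z}F\big(-1,p(s(t)-\omega),p(s(t)-\omega)\big)\,\mu(\mathrm d\omega)\longrightarrow0 .
\end{equation}
Moreover, no velocity scale carries a positive fraction of the mass:
\begin{equation}\label{eq:noscale}
\lim_{\delta\to0}\ \limsup_{t\to\infty}\ \sup_{R>0}\int_{R\le|v|\le t^\delta R}f_t(v)\dd v=0 .
\end{equation}
\end{theorem}

\noindent Theorems \ref{thm:path} and \ref{thm:law} are proved in subsection \ref{sec:phase}.

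The speeds thus spread between $t^{1/a}$ and $t^{1+1/a}$. By \eqref{eq:noscale}, no dilation of $f_t$ has a limit that charges $\R^3\setminus\{0\}$. By \eqref{eq:law}, the law of $\log|v|/\log t$ is asymptotically periodic in $\log\log t$, and it converges only if $\mu$ is uniform. Our last result shows that there is no universal asymptotic state.

\begin{theorem}[Multiplicity of asymptotic states]\label{thm:mult}
Fix $a\in(0,1)$, $K$ and $b$. The asymptotic states of the solutions with $f_0\in C_c^\infty(\R^3)$ are weakly dense in the set of probability measures on $\R/\mathbb Z$.
\end{theorem}

\noindent The proof is in subsection \ref{sec:mult}.

\section{Properties of the tagged particle}\label{sec:process}

\subsection{Preliminaries}

The jump rate $\nu$ is bounded on bounded time intervals. Hence $V$ is well defined and $t_n\to\infty$. The law of $V(t)$ and the density $f_t$ solve the same linear equation, obtained from \eqref{eq:main} by fixing the law of the collision partner to be $f_t$. They coincide, by Gronwall's lemma in total variation.

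Let $V_*^n$ and $\sigma_n$ be the partner and the angle of the $n$th collision. The \emph{state} of this collision is $\mathbf s_n=(t_n,V(t_n-),V_*^n)$. Let $\G_n$ be the $\sigma$-field generated by $\mathbf s_n$ and by the history before $t_n$. Thus $u_n$ is $\G_n$-measurable, while $\sigma_n$ has not yet been drawn. Given $\G_n$, the law $\beta$ of $\sigma_n$ has a density at most $\|b\|_\infty$ on $\mathbb S^2$. By Archimedes' theorem,
\begin{equation}\label{eq:arch}
\text{under $\beta$, the density of $\sigma\cdot e$ is at most $2\pi\|b\|_\infty$, for every unit vector $e$.}
\end{equation}

We often use the compensation formula: the expectation of a sum over collisions of a predictable quantity equals the expectation of its integral against the jump intensity. For example,
\begin{equation}\label{eq:comp}
\EE\sum_{t_n\le T}g(u_n)=\int_0^T\!\!\iint g(|q|)|q|^{-a}ff_*\dd t\quad(g\geq0),\qquad\text{and so}\qquad \EE\sum_{t_n\le T}u_n^a=T .
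\end{equation}

Set $t_0=0$, $M(t)=1+|V(0)|+\sum_{n\geq1,\,t_n\le t}u_n$ and $M_n=M(t_n)$. The $n$th jump has size at most $u_n$, the flow is linear, and $\|S_t\|\le1+K|t|$. Therefore
\begin{equation}\label{eq:M}
|V_\perp(t)|\le M(t),\qquad |S_{t'-t}V(t)|\le\big(1+K\max(t,t')\big)M(t)\qquad(t,t'\geq0).
\end{equation}

\subsection{Every particle collides infinitely often}\label{sec:infinite}

\begin{proof}[Proof of Theorem \ref{thm:frozen}, assertion 1]
Fix $T,R>0$. Let $E$ be the event that $|V(T)|\le R$ and that no collision occurs after $T$. It suffices to show that $\PP(E)=0$.

For $t\geq T$, let $g_t\le f_t$ be the law of $V(t)$ restricted to $E$. It is carried by the tube $\{|v_1|\le R(1+Kt),\ |v_\perp|\le R\}$. Cut this tube into at most $C(1+t)$ cells of diameter at most $3R$. Counting only pairs in the same cell and using the Cauchy--Schwarz inequality, we get
\[
\EE\big[\one_E\,\nu(t,V(t))\big]\geq\iint|v-v_*|^{-a}g_t(v)g_t(v_*)\dd v\dd v_*\geq\frac{(3R)^{-a}\,\PP(E)^2}{C(1+t)} .
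\]
On the other hand, let $T'$ be the first collision time after $T$. The compensation formula gives $\EE\int_T^{T'}\nu(t,V(t))\dd t=\PP(T'<\infty)\le1$. Since $T'=\infty$ on $E$ and $1/(1+t)$ is not integrable, $\PP(E)=0$.
\end{proof}

\section{Construction of the asymptotic state}\label{sec:construction}

In this section $0<a<1$ and $x_n=\log u_n$. In subsections \ref{sec:invert} and \ref{sec:upper}, all constants are positive and depend only on $a$, $K$ and $\|b\|_\infty$.

\subsection{Inverting the hyperbolic part between two collisions}\label{sec:invert}

Fix a state $\mathbf s=(t,v,v_*)$ with angular law $\beta$. Put $u=|v-v_*|$ and $w=(v+v_*)/2$. The characteristic issued from this collision and its integrating factor are
\[
v_\sigma(\tau)=S_\tau\Big(w+\frac u2\sigma\Big),\qquad
\mathcal E_\sigma(\tau)=\exp\Big(-\int_0^\tau\nu\big(t+\tau',v_\sigma(\tau')\big)\dd\tau'\Big).
\]
Integration against $\mathcal E_\sigma(\tau)\dd\tau$ inverts $-\mathcal A$, where $\mathcal A=\partial_t-Kv_2\partial_{v_1}-\nu$. Composing with the jump, we obtain
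\begin{equation}\label{eq:T}
\mathcal TF(\mathbf s)=\int\beta(\mathrm d\sigma)\int_0^\infty\mathcal E_\sigma(\tau)\int_{\R^3}F\big(t+\tau,v_\sigma(\tau),z\big)\frac{f_{t+\tau}(z)}{|v_\sigma(\tau)-z|^a}\dd z\dd\tau .
\end{equation}
By construction, $\EE[F(\mathbf s_{n+1})\mid\G_n]=\mathcal TF(\mathbf s_n)$. This identity holds for every $a\in(0,2)$. We compare $\mathcal T$ with the scalar functions
\[
\ell(\tau)=u(1+K\tau),\qquad k(\tau)=\int\frac{f_{t+\tau}(z)}{(\ell(\tau)+|z-S_\tau w|)^{a}}\dd z\le\ell(\tau)^{-a}.
\]

\begin{lemma}\label{lem:smooth}
For all $\sigma$, $\tau$ and $z$ we have $|v_\sigma(\tau)-z|\le\ell(\tau)+|z-S_\tau w|$. In particular $\nu(t+\tau,v_\sigma(\tau))\geq k(\tau)$. Conversely, for $0<r\le\infty$,
\begin{equation}\label{eq:smooth}
\int\beta(\mathrm d\sigma)\int_{|v_\sigma(\tau)-z|\le r}\frac{f_{t+\tau}(z)}{|v_\sigma(\tau)-z|^a}\dd z\le Ck(\tau)\min\Big(1,\frac r{\ell(\tau)}\Big)^{1-a}.
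\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $|v_\sigma(\tau)-S_\tau w|\le\ell/2$. To prove \eqref{eq:smooth}, fix $z$ and let $d=|z-S_\tau w|$.

Suppose that $d\le2\ell$, so that $|v_\sigma-z|\le3\ell$. The first coordinate of $v_\sigma(\tau)$ is $\frac u2(\sigma_1-K\tau\sigma_2)$ plus a term independent of $\sigma$. By \eqref{eq:arch}, its density is at most $C/\ell$. Since $a<1$,
\[
\int_{|v_\sigma-z|\le r}\frac{\beta(\mathrm d\sigma)}{|v_\sigma-z|^a}\le\frac C\ell\min(r,3\ell)^{1-a}\le\frac{C'}{(\ell+d)^a}\min\Big(1,\frac r\ell\Big)^{1-a}.
\]
If $d>2\ell$, then $|v_\sigma-z|\geq(\ell+d)/2>\ell$. The same integral then vanishes for $r\le\ell$, and it is at most $2^a(\ell+d)^{-a}$ for $r>\ell$. We conclude by integrating against $f_{t+\tau}(z)\dd z$.
\end{proof}

\begin{proposition}[Bounds on $\mathcal T$]\label{prop:T}
There are constants $C,c,c_1,h_0$ such that the following hold almost surely, for $n\geq1$, $y\geq0$ and any $\G_n$-measurable $h>0$.
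\begin{enumerate}
\item $\PP(t_{n+1}-t_n\le h\mid\G_n)\le Cu_n^{-a}h^{1-a}$.
\item $\PP(x_{n+1}\le\theta x_n-y\mid\G_n)\le Ce^{-(1-a)y/2}$.
\item If $h\geq h_0$, then $\PP(u_{n+1}\geq c_1u_nh\mid\G_n)\geq c\exp(-Cu_n^{-a}h^{1-a})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use \eqref{eq:T} with $\mathbf s=\mathbf s_n$.

1. By $\mathcal E_\sigma\le1$ and \eqref{eq:smooth} with $r=\infty$, the probability is at most $C\int_0^hk\le C'u^{-a}h^{1-a}$.
\medskip

2. By Lemma \ref{lem:smooth}, $\mathcal E_\sigma(\tau)\le\exp(-\int_0^\tau k)$ for every $\sigma$. Hence
\[
\PP(t_{n+1}-t_n>h,\ u_{n+1}\le r\mid\G_n)\le C\int_h^\infty k(\tau)e^{-\int_0^\tau k}\Big(\frac r{\ell(\tau)}\Big)^{1-a}\dd\tau\le C\Big(\frac r{Kuh}\Big)^{1-a}.
\]
Take $r=e^{-y}u^\theta$ and $h=e^{-y/2}u^{a\theta}$, and add the bound of assertion 1.
\medskip

3. Choose $\Sigma_1=\{\sigma_2\le\alpha_1\}$ and $\Sigma_2=\{\sigma_2\geq\alpha_2\}$, each of $\beta$-measure $1/3$. By \eqref{eq:arch}, $\alpha_2-\alpha_1$ is bounded below by a positive constant. Looking at the first coordinate, we find $c_1$ and $h_0$ such that
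\begin{equation}\label{eq:sep}
|v_\sigma(\tau)-v_{\tilde\sigma}(\tau)|\geq2c_1u\tau\qquad(\sigma\in\Sigma_1,\ \tilde\sigma\in\Sigma_2,\ \tau\geq h_0).
\end{equation}
Let $m_i(\tau)=\int_{\Sigma_i}\mathcal E_\sigma(\tau)\beta(\mathrm d\sigma)$. By \eqref{eq:smooth} we have $0\le-m_i'\le Ck$. By \eqref{eq:smooth} and Jensen's inequality,
\[
m_i(h)\geq\tfrac13\exp(-Cu^{-a}h^{1-a})=:2m .
\]
Since $t_{n+1}<\infty$ almost surely, $m_i(\tau)\to0$ as $\tau\to\infty$. Let $h'>h$ be the first time at which $\min(m_1,m_2)=m$. Then $m\le C\int_h^{h'}k$.

Let $\tau\in[h,h']$ and $z\in\R^3$. By \eqref{eq:sep}, there is $i\in\{1,2\}$ such that $|v_\sigma(\tau)-z|\geq c_1uh$ for all $\sigma\in\Sigma_i$. We keep only these $\sigma$ in \eqref{eq:T} and use the first claim of Lemma \ref{lem:smooth}. This gives
\[
\PP(u_{n+1}\geq c_1uh\mid\G_n)\geq m\int_h^{h'}k\geq m^2/C.\qedhere
\]
\end{proof}

\begin{lemma}[Iteration]\label{lem:lower}
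For $n\geq1$ and $\G_n$-measurable $y\geq0$,
\begin{equation}\label{eq:lower}
\PP\Big(\inf_{j\geq0}\theta^{-j}x_{n+j}<x_n-y\Bigm|\G_n\Big)\le Ce^{-cy}.
\end{equation}
In particular, on $\{u_n\geq1\}$,
\begin{equation}\label{eq:run}
\PP\big(x_{n+j}\geq\theta^{j-1}x_n\text{ for all }j\geq1\mid\G_n\big)\geq1-Cu_n^{-c}.
\end{equation}
\end{lemma}

\begin{proof}
Let $y'\geq0$. By Proposition \ref{prop:T}, outside an event of conditional probability $Ce^{-cy'}$ we have $x_{n+j+1}\geq\theta x_{n+j}-y'-j$ for all $j\geq0$. Then $\theta^{-j}x_{n+j}\geq x_n-y'/(\theta-1)-C$ for all $j$. This is \eqref{eq:lower}, after a change of constants. The choice $y=(1-\theta^{-1})x_n$ gives \eqref{eq:run}.
\end{proof}

These conditional bounds remain valid when $n$ is a stopping index for $(\G_n)$, as one sees by splitting according to its value.

\subsection{An upper bound on the flights}\label{sec:upper}

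The next lemma uses the nonlinearity. Particles that avoid collisions for a long time are available to each other as partners, so there cannot be many of them.

\begin{lemma}\label{lem:upper}
For $L\geq1$, let $E_n(L)=\{M_n\le L,\ t_n\le L^{a\theta}\}$. For all $y\geq0$,
\begin{equation}\label{eq:up1}
\PP\Big(\bigcup_{n\geq0}E_n(L)\cap\big\{\max(M_{n+1},t_{n+1}^{1/a})>e^yL^\theta\big\}\Big)\le Ce^{-cy}.
\end{equation}
Moreover, for each $n\geq0$,
\begin{equation}\label{eq:up2}
\PP\Big(E_n(L)\cap\Big\{\limsup_{j\to\infty}\theta^{-j}x_{n+j}>\log L+y\Big\}\Big)\le Ce^{-cy}.
\end{equation}
\end{lemma}

\begin{proof}
Let $0<\eta<1$ and $h=(L^a\eta^{-2})^\theta\geq L^{a\theta}$. Let $E$ be the event that $M(h)\le L$ and that no collision occurs in $(h,2h]$.

If $M(h)\le L$, then by \eqref{eq:M} the free trajectory issued from $V(h)$ stays in the ball $\{|v|\le(1+2K)hL\}$ during $[h,2h]$. This ball therefore has $f_t$-mass at least $\PP(E)$ for $t\in[h,2h]$, and on it $\nu\geq c\,\PP(E)(hL)^{-a}$. Since $h^{1-a}L^{-a}=\eta^{-2}$, the Markov property at time $h$ gives
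\[
\PP(E)\le\exp\big(-c\,\PP(E)\eta^{-2}\big),\qquad\text{hence}\qquad\PP(E)\le C\eta .
\]
By \eqref{eq:comp}, the event $E'$ that some collision in $[0,2h]$ has $u_j^a>2h/\eta$ has probability at most $\eta$. On $E_n(L)\setminus(E\cup E')$ we have $t_{n+1}\le2h$, and therefore
\[
\max(M_{n+1},t_{n+1}^{1/a})\le L+(2h/\eta)^{1/a}\le C\eta^{-(2\theta+1)/a}L^\theta .
\]
This proves \eqref{eq:up1}.

Next let $y'\geq0$, $L_0=L$ and $L_{j+1}=e^{y'+j}L_j^\theta$. We apply \eqref{eq:up1} to each $L_j$. Outside an event of probability $Ce^{-cy'}$, the event $E_{n+j}(L_j)$ implies $E_{n+j+1}(L_{j+1})$ for every $j$. Since $u_{n+j}\le M_{n+j}$ and $\theta^{-j}\log L_j\le\log L+y'/(\theta-1)+C$, we obtain \eqref{eq:up2}.
\end{proof}

\subsection{Small collisions do not accelerate the gas}

By \eqref{eq:run}, one violent collision is likely to start an unending acceleration. We must still rule out a part of the gas that never has such a collision. The first step is to locate this part. From now on, constants may also depend on $f_0$ and on the exponent $\alpha$ below.

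\begin{proposition}\label{prop:conf}
For all $R>0$ and $\alpha>1$, we have $\PP\big(\sup_nu_n\le R,\ |V(T)|>T^\alpha\big)\to0$ as $T\to\infty$.
\end{proposition}

Let $T$ be large, $\delta=(\alpha-1)/3$ and $\rho=T^\delta$. We call a collision \emph{large} if $u_n>\rho$, and \emph{small} otherwise. Let $N$ be the number of large collisions in $[0,T]$. Let $G$ be the event that no small collision follows a large one in $[0,T]$. Let $Q_\rho$ be the collision operator with kernel $B\one_{|q|\le\rho}$. We need two lemmas.

\begin{lemma}\label{lem:N}
As $T\to\infty$, we have $\PP(G)\to1$ and $\EE N^2\le C$.
\end{lemma}

\begin{proof}
By \eqref{eq:run} at the first large collision, $\PP(G^c)\le C\rho^{-c}$.

Fix $j_0\geq1$ with $\delta\theta^{j_0-1}\geq1/a$, and suppose that collision $n$ is large. By \eqref{eq:run}, $u_{n+j_0}\geq T^{1/a}$ outside conditional probability $C\rho^{-c}$. In that case, by Proposition \ref{prop:T}, the following flight lasts longer than $T$ outside conditional probability $CT^{-a}$. So, for large $T$, we have $\PP(N\geq j+j_0+1)\le\frac12\PP(N\geq j)$ for all $j\geq1$.
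\end{proof}

\begin{lemma}\label{lem:small}
If $\varphi(t,v)$ is bounded and has a bounded Hessian in $v$, then for large $T$
\[
\int_0^T\Big|\int\varphi\,Q_\rho(f_t,f_t)\dd v\Big|\dd t\le C\|\nabla_v^2\varphi\|_\infty\,\rho^2\log T .
\]
\end{lemma}

\begin{proof}
Define
\[
\mathcal D=\int_0^T\!\!\iiint B\big(\sqrt{ff_*}-\sqrt{f'f'_*}\big)^2,\quad
Y=\int_0^T\!\!\iint_{|q|\le\rho}|q|^2ff_*,\quad
Y_2=\int_0^T\!\!\iint_{|q|\le\rho}q_2^2ff_* .
\]

\emph{Entropy.} Since $a<1$, \eqref{eq:comp} gives $\EE M(T)^a\le C+T$. By \eqref{eq:M} and Jensen's inequality, $\EE\log(1+|V(T)|)\le C\log T$. The entropy of $f_T$ relative to the probability density $c(1+|v|)^{-4}$ is nonnegative, so $H(f_T)\geq-C\log T$. As $(x-y)\log(x/y)\geq4(\sqrt x-\sqrt y)^2$, the entropy inequality yields
\begin{equation}\label{eq:D}
\mathcal D\le C\log T .
\end{equation}

\emph{The collision term.} The usual symmetrization gives
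\[
\int\varphi\,Q_\rho(f,f)=\frac14\iiint_{|q|\le\rho}B\,(ff_*-f'f'_*)(\varphi'+\varphi'_*-\varphi-\varphi_*).
\]
By Taylor's formula at $(v+v_*)/2$, the last factor is at most $\|\nabla_v^2\varphi\|_\infty|q|^2$ in absolute value. We factor $ff_*-f'f'_*$ as a difference of squares and apply the Cauchy--Schwarz inequality. Since $|q|^{4-a}\le\rho^{2-a}|q|^2$, we get
\begin{equation}\label{eq:CS}
\int_0^T\Big|\int\varphi\,Q_\rho(f,f)\Big|\dd t\le C\|\nabla_v^2\varphi\|_\infty\big(\rho^{2-a}\,\mathcal D\,Y\big)^{1/2}.
\end{equation}

\emph{Isotropy.} By \eqref{eq:arch}, $\int b\,\sigma_2^2\dd\sigma\geq c$, whatever the direction of $q$. The relative velocity after the collision is $|q|\sigma$. Exchanging pre- and post-collisional variables, we find
\begin{equation}\label{eq:iso}
cY\le\int_0^T\!\!\iiint_{|q|\le\rho}b\,|q|^2\sigma_2^2\,ff_*=\int_0^T\!\!\iiint_{|q|\le\rho}b\,q_2^2\,f'f'_*\le2Y_2+2\rho^{2+a}\mathcal D .
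\end{equation}

\emph{An interaction functional.} Let $\Psi(q)=\arctan(q_1/\rho)\arctan(q_2/\rho)$. This function is even and bounded, with $\|\nabla^2\Psi\|_\infty\le C\rho^{-2}$ and
\[
q_2\,\partial_1\Psi(q)=\frac{(q_2/\rho)\arctan(q_2/\rho)}{1+q_1^2/\rho^2}\geq c\rho^{-2}q_2^2\,\one_{|q|\le\rho}.
\]
The map $t\mapsto f_t\circ S_t$ is locally Lipschitz in $L^1$, and the energy is locally bounded. We may therefore differentiate:
\[
\frac{\mathrm d}{\mathrm dt}\iint\Psi(q)ff_*=-K\iint q_2\,\partial_1\Psi(q)\,ff_*+2\int(\Psi*f)\,Q(f,f).
\]
We integrate over $[0,T]$. By \eqref{eq:comp}, the contribution of $Q-Q_\rho$ is at most $C\,\EE N\le C'$. That of $Q_\rho$ is bounded by \eqref{eq:CS}. Hence
\[
Y_2\le C\rho^2+C\big(\rho^{2-a}\,\mathcal D\,Y\big)^{1/2}.
\]
Since $Y\le\rho^2T$ is finite, this combines with \eqref{eq:iso} and \eqref{eq:D} to give $Y\le C\rho^{2+a}\log T$. Inserting this bound in \eqref{eq:CS} proves the lemma.
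\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conf}]
Let $\chi\in C_c^\infty(\R^3;[0,1])$ equal $1$ near the origin, and let $W=T^{2\delta}$. For $0\le t\le T$, set
\[
\varphi(t,v)=\chi\Big(\frac{v_1+Ktv_2}{TW},\frac{v_2}W,\frac{v_3}W\Big),\qquad X(t)=\varphi(t,V(t)).
\]
Then $\|\nabla_v^2\varphi\|_\infty\le CW^{-2}$, and $X$ is constant between collisions. Let $J$ be the sum of the jumps of $X$ at the small collisions in $[0,T]$. By the compensation formula and Lemma \ref{lem:small},
\[
|\EE J|=\Big|\int_0^T\!\!\int\varphi\,Q_\rho(f,f)\Big|\le CW^{-2}\rho^2\log T\longrightarrow0 .
\]
On $G$ the small collisions come first, so the sum telescopes and $J\le1-X(0)$. If $N=0$, then $J=X(T)-X(0)$. In all cases $J\le1+N$. Therefore
\[
\one_{N=0}\,(1-X(T))\le-J+1-X(0)+(1+N)\one_{G^c}.
\]
The expectation of the right-hand side tends to $0$, by dominated convergence and Lemma \ref{lem:N}. Finally, for large $T$, the condition $\sup_nu_n\le R$ implies $N=0$, and $|V(T)|>T^\alpha$ implies $X(T)=0$.
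\end{proof}

\subsection{Construction of the asymptotic state}\label{sec:phase}

\begin{proof}[Proof of Theorem \ref{thm:path}]
Let $\Omega_\infty=\{\sup_nu_n=\infty\}$. By assertion 3 of Proposition \ref{prop:T}, $u_2$ exceeds any given number with positive probability. Hence $\PP(\Omega_\infty)>0$, by \eqref{eq:run}. Statements about trajectories below hold almost surely, and the constants in $O(\cdot)$ may be random.
\medskip

\textbf{Step 1: \eqref{eq:path} holds on $\Omega_\infty$.} We apply \eqref{eq:run} at the first index with $u_n\geq R$, and let $R\to\infty$. This shows that $\liminf\theta^{-n}x_n>0$ on $\Omega_\infty$. By Proposition \ref{prop:T} and the Borel--Cantelli lemma, for large $n$,
\begin{equation}\label{eq:BC1}
x_{n+1}\geq\theta x_n-n,\qquad\log t_{n+1}\geq a\theta x_n-n .
\end{equation}
On $\Omega_\infty$ it follows that $\liminf\theta^{-n}(x_{n+1}-x_n)>0$. In particular $M_n/u_n\to1$.

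Set $r_n=(a\theta)^{-1}\log t_n$ and $\xi_n=\max(\log M_n,r_n)$, so that $\xi_n\to\infty$. We apply \eqref{eq:up1} with $L=e^j$ and $y=C'\log j$, where $C'$ is so large that the probabilities are summable in $j$. Taking $j=\lceil\xi_n\rceil$, we find for large $n$
\[
\max(\log M_{n+1},\theta r_{n+1})\le\theta\xi_n+C\log\xi_n .
\]
This implies $\xi_{n+1}\le2\theta\xi_n$ eventually, so $\log\xi_n=O(n)$. On $\Omega_\infty$ we thus have
\begin{equation}\label{eq:BC2}
\max(x_{n+1},\theta r_{n+1})\le\theta\max(x_n,r_n)+O(n).
\end{equation}
Consequently, for large $n$,
\[
r_{n+1}-x_{n+1}\le(r_n-x_n)_+-(x_{n+1}-x_n)+O(n)\le(r_n-x_n)_+-1,
\]
and so $r_n\le x_n$ eventually. Now \eqref{eq:BC1} and \eqref{eq:BC2} give $x_{n+1}=\theta x_n+O(n)$ and $\log t_{n+1}=a\theta x_n+O(n)$. Hence $Z=\lim\theta^{-n}x_n$ exists in $(0,\infty)$, and \eqref{eq:path} holds on $\Omega_\infty$.

We record what this means for the velocity. By \eqref{eq:arch}, each coordinate of $V(t_n)$ has conditional density at most $C/u_n$. By the Borel--Cantelli lemma and \eqref{eq:M}, on $\Omega_\infty$, for large $n$ and $t_n\le t<t_{n+1}$,
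\begin{equation}\label{eq:V}
\frac{u_n}{n^2}\le|V_2(t)|,\,|V_3(t)|\le2u_n,\qquad\Big|\frac{V_1(t)}{KtV_2(t)}+1\Big|\le\frac{Cn^2t_n}t .
\end{equation}
For the last bound, note that $V_1(t)+KtV_2(t)$ is the first coordinate of $S_{-t_n}V(t_n)$, which is at most $(1+Kt_n)M_n$ in absolute value.
\medskip

\textbf{Step 2: $\PP(\Omega_\infty)=1$.} We show that the accelerated particles would hit any remaining part of the gas. Suppose that $m=\PP(\sup_nu_n\le R)>0$ for some $R$. Let $g_t$ be the law of $V(t)$ restricted to the event that no collision before $t$ has $u_n>R$. The compensation formula, applied to the first such collision, gives
\begin{equation}\label{eq:first}
\int_0^\infty\!\!\iint_{|v-v_*|>R}|v-v_*|^{-a}g_t(v)f_t(v_*)\dd v\dd v_*\dd t\le1 .
\end{equation}
Fix $\alpha\in(1,1/a)$. By Proposition \ref{prop:conf}, there is $T_0>R^{1/\alpha}$ such that $g_t$ gives mass at least $m/2$ to $\{|v|\le t^\alpha\}$ for all $t\geq T_0$. For such $v$ and for $|v_*|\geq2t^\alpha$, we have $R<|v-v_*|\le2|v_*|$. So \eqref{eq:first} implies
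\begin{equation}\label{eq:finite}
\EE\int_{T_0}^\infty|V(t)|^{-a}\,\one_{|V(t)|\geq2t^\alpha}\dd t<\infty .
\end{equation}

Now work on $\Omega_\infty$, with $n$ large and $t_{n+1}/2\le t<t_{n+1}$. By \eqref{eq:path}, $n^2t_n/t$ is small. Then \eqref{eq:V} gives $c\,tu_n/n^2\le|V(t)|\le Ctu_n$, and therefore
\[
\log|V(t)|=(a\theta+1)Z\theta^n+O(n)=a^{-1}\log t+O(n).
\]
The indicator in \eqref{eq:finite} thus equals $1$. This time interval contributes at least $c\,t_{n+1}^{1-a}u_n^{-a}$ to the integral.

By Proposition \ref{prop:T}, there is $c'>0$ with $\PP(t_{n+1}^{1-a}u_n^{-a}\geq c'\mid\G_n)\geq1/2$ for all $n$. By L\'evy's conditional Borel--Cantelli lemma, these events occur infinitely often. The integral in \eqref{eq:finite} is therefore infinite on $\Omega_\infty$. This contradicts $\PP(\Omega_\infty)>0$.
\medskip

\textbf{Step 3: $Z$ has no atom.} Fix $\zeta>0$ and $y>1$. By \eqref{eq:lower}, there is $y_0$ such that
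\[
\PP(\theta^{n+1}Z\geq x_{n+1}-y_0\mid\G_{n+1})\geq1/2 .
\]
On the event $\{x_n\geq\zeta\theta^n-y\}$, with $n$ large, we apply assertion 3 of Proposition \ref{prop:T} with $h=c_1^{-1}e^{\theta y+y_0+1}u_n^{a\theta}$. The quantity $u_n^{-a}h^{1-a}$ depends only on $y$. So, with conditional probability at least some $c_y>0$, we have $x_{n+1}\geq\zeta\theta^{n+1}+y_0+1$. Hence
\[
\PP(Z>\zeta\mid\G_n)\geq c_y/2\qquad\text{on }\{x_n\geq\zeta\theta^n-y\}.
\]
By L\'evy's zero--one law, the left-hand side tends to $0$ on $\{Z=\zeta\}$. On this event, therefore, $x_n<\zeta\theta^n-y$ for all large $n$.

Put $L_n=2\exp(\zeta\theta^n-y)$. On $\{Z=\zeta\}$ we have $M_n/u_n\to1$ and $\log t_n\sim a\log L_n$, so $E_n(L_n)$ holds for large $n$. We also have $\theta^nZ>\log L_n+y-1$ there. By \eqref{eq:up2} and Fatou's lemma, $\PP(Z=\zeta)\le Ce^{-c(y-1)}$. Letting $y\to\infty$ completes the proof.
\end{proof}

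\begin{proof}[Proof of Theorem \ref{thm:law}]
Let $\omega=\log(aZ)/\log\theta$. By \eqref{eq:path}, $s(t_n)=n+\omega+o(1)$. Let $\lambda(\varepsilon)$ be the largest $\mu$-measure of an arc of length $\varepsilon$. Since $\mu$ has no atom, $\lambda(\varepsilon)\to0$ as $\varepsilon\to0$.

Fix $\varepsilon>0$ and let $t\to\infty$. Outside an event of probability $\lambda(2\varepsilon)+o(1)$, the following hold with $n=\lfloor s(t)-\omega\rfloor$:
\[
\varepsilon<\{s(t)-\omega\}<1-\varepsilon,\qquad t_n\le t<t_{n+1},\qquad\log t_n\le\theta^{-\varepsilon/2}\log t .
\]
Then \eqref{eq:V} gives $V_1(t)/(KtV_2(t))=-1+o(1)$. For $j=2,3$, it gives
\[
\frac{\log|V_j(t)|}{\log t}=\frac{a^{-1}\theta^{n+\omega}+O(n)}{\theta^{s(t)}}=p(s(t)-\omega)+o(1).
\]
As $\varepsilon$ is arbitrary, these errors tend to $0$ in probability. This proves \eqref{eq:law}.

It also shows that $\log|V(t)|/\log t-1-p(s(t)-\omega)\to0$ in probability. The preimage under $p$ of an interval of length $3\delta$ is an arc of length at most $C\delta$. The upper limit in \eqref{eq:noscale} is therefore at most $\lambda(C\delta)$.
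\end{proof}

\begin{remark}
Like the operator in \cite{DGL}, $\mathcal T$ has a continuum of eigenvalues with positive eigenfunctions. By \eqref{eq:up2} with $n=0$ and $L=e^y$, all moments of $Z$ are finite. The variable $\theta^nZ=\lim_j\theta^{-j}x_{n+j}$ is the same functional of the future for every $n$. So, for $\kappa\geq0$, the formula $\varphi_\kappa(\mathbf s_n)=\EE[(\theta^nZ)^\kappa\mid\G_n]$ defines a function with $\mathcal T\varphi_\kappa=\theta^\kappa\varphi_\kappa$. It is finite and positive almost everywhere for the law of each $\mathbf s_n$.
\end{remark}

\section{Applications: multiplicity of states and absence of scattering}\label{sec:appl}

\subsection{Prescribing the asymptotic state}\label{sec:mult}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
It suffices to approximate a finitely supported probability measure $\sum_ip_i\delta_{\omega_i}$, with $\omega_i\in[0,1)$. Fix a probability density $\chi$ such that $\sqrt\chi$ is smooth and supported in the unit ball. For a large integer $j$, let
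\[
L_i=\exp\big(a^{-1}\theta^{j+\omega_i}\big),\qquad V(0)=\tfrac12u_0\sigma_0 ,
\]
where $u_0=L_i$ with probability $p_i$, and $\sigma_0$ is independent of $u_0$ with density $\chi$. The density $f_0$ of $V(0)$ is in $C_c^\infty$ and has finite Fisher information. It therefore generates a solution.

The proofs of Lemma \ref{lem:smooth} and of assertions 1 and 2 of Proposition \ref{prop:T} use only two properties of $\beta$: that $|\sigma|\le1$, and that the projections $\sigma\cdot e$ have bounded densities. So \eqref{eq:lower} also holds for $n=0$, with $x_0=\log u_0$ and $\G_0$ generated by $u_0$. This gives $\PP(Z<x_0-y)\le Ce^{-cy}$.

Since $M_0\le u_0$ for large $j$, \eqref{eq:up2} gives $\PP(u_0=L_i,\ Z>x_0+y)\le Ce^{-cy}$ for each $i$. The constants do not depend on $j$. Hence $Z/x_0\to1$ in probability as $j\to\infty$. On $\{u_0=L_i\}$ we have $\log(ax_0)/\log\theta=j+\omega_i$, so the asymptotic states converge to $\sum_ip_i\delta_{\omega_i}$.
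\end{proof}

\subsection{No solution becomes collisionless}\label{sec:scattering}

We begin with a substitute for Lemma \ref{lem:N} when $a\geq1$.

\begin{lemma}\label{lem:verysoft}
Let $1\le a<2$ and $T\geq3$. Set $\rho=C_0(\log T)^{1/a}$ if $a>1$, and $\rho=C_0(\log T)^2$ if $a=1$. If the constant $C_0$ is large enough, then
\[
\int_0^T\!\!\iint_{|q|>\rho}|q|^{-a}ff_*\dd t\le2 .
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:T}. By \eqref{eq:arch}, we can fix $\varepsilon>0$ such that $\Sigma=\{|\sigma_1|\geq\varepsilon\}$ satisfies $\beta(\Sigma)\geq3/4$. Consider the orthonormal basis
\[
e_\tau=\frac{(1,-K\tau,0)}{\sqrt{1+K^2\tau^2}},\qquad e_\tau'=\frac{(K\tau,1,0)}{\sqrt{1+K^2\tau^2}},\qquad(0,0,1).
\]
There is $\tau_0\geq2$ such that $|\sigma\cdot e'_\tau|\geq\varepsilon/2$ on $\Sigma$ for $\tau\geq\tau_0$. For these $\tau$, the image of $\beta|_\Sigma$ under $\sigma\mapsto(\sigma\cdot e_\tau,\sigma_3)$ has a uniformly bounded density. Keeping the first and third coordinates of $v_\sigma(\tau)-z$, we get
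\[
\int_\Sigma\frac{\beta(\mathrm d\sigma)}{|v_\sigma(\tau)-z|^a}\le\frac C{u^a}\sup_{\bar x,\bar y}\int_{[-1,1]^2}\frac{\dd x\dd y}{\big(\tau^2(x-\bar x)^2+(y-\bar y)^2\big)^{a/2}} .
\]
We integrate first in $x$ and use $a<2$. The right-hand side is at most $Cu^{-a}/\tau$ if $a>1$, and at most $Cu^{-a}(\log\tau)/\tau$ if $a=1$. For $\tau\le\tau_0$ the left-hand side is at most $Cu^{-a}$, because $\sup_z\int_{\mathbb S^2}|\sigma-z|^{-a}\dd\sigma<\infty$.

Hence, on $\{u_n>\rho\}$,
\[
\PP(t_{n+1}-t_n\le T\mid\G_n)\le\tfrac14+CC_0^{-a}\le\tfrac12 .
\]
The expected number of collisions in $[0,T]$ with $u_n>\rho$ is therefore at most $2$. We conclude by \eqref{eq:comp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frozen}, assertions 2 and 3]
Let $m(t)=\int_{-1}^1\min(\varrho_t,1)\le\PP(|V_\perp(t)|\le R(t))$. If $a<1$, then $m(t)\to0$ by Theorem \ref{thm:law}, since $p>1/a-1>0$.

Let $1\le a<2$. Take $\rho$ as in Lemma \ref{lem:verysoft}, with $T$ so large that $R(T)\le\rho$. Fix $\delta\in(0,1)$ and $\Lambda=9/\delta^2$. Consider a time $t\in[\Lambda\rho,T]$ with $m(t)\geq\delta$, and write $R=R(t)$.

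There is a density $g\le f_t$ of mass $m(t)$, carried by $\{|v_1|\le Rt,\ |v_\perp|\le R\}$, whose $v_1$-marginal is at most $1/(Rt)$. Cut $[-Rt,Rt]$ into at most $3Rt/(\Lambda\rho)$ intervals of length at most $\Lambda\rho$. The Cauchy--Schwarz inequality and the bound on the marginal give, respectively,
\[
\iint_{|q_1|\le\Lambda\rho}gg_*\geq\frac{\delta^2\Lambda\rho}{3Rt}=\frac{3\rho}{Rt},\qquad\iint_{|q_1|\le\rho}gg_*\le\frac{2\rho}{Rt}.
\]
So the pairs with $\rho<|q|\le(\Lambda+2)\rho$ have mass at least $\rho/(Rt)$. By Lemma \ref{lem:verysoft},
\[
\int_1^T\one_{m(t)\geq\delta}\frac{\dd t}t\le\log(\Lambda\rho)+2(\Lambda+2)^aR(T)\rho^{a-1}=o(\log T).
\]
As $\delta$ is arbitrary and $m\le1$, assertion 2 follows.

Finally, suppose that $f_t\circ S_t\to f_\infty$ in $L^1$, and take $R$ constant. Up to an error $o(1)$ in $L^1$, $\varrho_t$ is the density of $(v_1/t-Kv_2)/R$ under $f_\infty\one_{|v_\perp|\le R}$. This converges in $L^1$ to the density of $-Kv_2/R$, because the linear map $v\mapsto(v_1,v_2-v_1/(Kt),v_3)$ tends to the identity. For large $R$ the limit charges $(-1,1)$. Then $m(t)$ has a positive limit, which contradicts assertion 2.
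\end{proof}

\appendix
\section{The Cauchy problem}\label{app}

Let $I(f)=4\int|\nabla\sqrt f|^2$ be the Fisher information. We use the following case of the theorem of Imbert, Silvestre and Villani \cite{ISV}. In dimension three, suppose that the kernel is $\Phi(|q|)\,b$ with $r|\Phi'(r)|\le2\Phi(r)$. Then $I$ is nonincreasing along smooth, rapidly decaying solutions of $\partial_tf=Q(f,f)$. This result is needed only to produce solutions.

\begin{proposition}\label{prop:cauchy}
Let $f_0$ be a probability density with $\int|v|^2f_0+I(f_0)<\infty$. Then \eqref{eq:main} has a unique solution with datum $f_0$, in the sense of Definition \ref{def:sol}.
\end{proposition}

\begin{proof}
Replace $r^{-a}$ by $\Phi_\varepsilon(r)=(\varepsilon^2+r^2)^{-a/2}$, which satisfies $r|\Phi_\varepsilon'|\le2\Phi_\varepsilon$. The corresponding operator $Q^\varepsilon$ is a bounded quadratic map on $L^1$. The regularized equation therefore has a unique global solution $f^\varepsilon$ among probability densities. It is the $L^1$ limit of the scheme that alternates collision steps and shear steps.

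A collision step preserves the energy. It does not increase $I$, by \cite{ISV}, approximation of the datum and lower semicontinuity of $I$. A shear step of length $h$ multiplies both quantities by at most $\|S_h\|^2\le e^{Kh}$. Hence both grow at most like $e^{Kt}$ along $f^\varepsilon$. By Hardy's inequality,
\[
\sup_v\int|v-v_*|^{-2}f^\varepsilon_t(v_*)\dd v_*\le I(f_t^\varepsilon)\le e^{Kt}I(f_0).
\]
This bounds the frequency $\nu_{f^\varepsilon}=|\cdot|^{-a}*f^\varepsilon$, uniformly in $\varepsilon$. Since $0\le r^{-a}-\Phi_\varepsilon(r)\le\varepsilon^{2-a}r^{-2}$, it also gives
\[
\|(Q-Q^\varepsilon)(f_t^\varepsilon,f_t^\varepsilon)\|_{L^1}\le2\varepsilon^{2-a}e^{Kt}I(f_0).
\]
For any two densities,
\[
\|Q(f,f)-Q(g,g)\|_{L^1}\le2\big(\|\nu_f\|_\infty+\|\nu_g\|_\infty\big)\|f-g\|_{L^1}.
\]
By Gronwall's lemma, $f^\varepsilon$ converges in $C([0,T];L^1)$ for every $T$, and the limit satisfies the integral equation of Definition \ref{def:sol}. The same estimate gives uniqueness.

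Finally, $H(f_0)$ is finite by the Sobolev inequality. The shear preserves $H$, so the classical $H$-theorem for bounded kernels gives the entropy inequality for $f^\varepsilon$. This inequality and the bounds on $\nu$ and on the energy pass to the limit, by Fatou's lemma and the lower semicontinuity of $H$ under an energy bound.
\end{proof}

\end{document}
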